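\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\br}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\title{The quasi-local conservation laws of the Hubbard model\\ in dimension two and higher}
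\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all the conserved quantities with exponentially decaying density of the Hubbard model on $\Z^d$, for $d\ge2$ and any nonzero coupling. They are the linear combinations of the Hamiltonian and of the six generators of the $SO(4)$ symmetry. The decay rate is arbitrary, and no invariance under translations or gauge transformations is assumed. Up to now, additional conserved quantities had been excluded for this model only when they have finite range. We also show that the stationary Gibbs states of exponentially decaying interactions are thermal. The proof relies on the scattering of fast electrons on impurities immersed in a Fermi sea, continued to large imaginary momenta.
\end{abstract}

\noindent{\bf Key words:} Hubbard model, quasi-local charges, non-integrability, collision invariants

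\section{Introduction}

Electrons moving on the lattice $\Z^d$ are described by fields $a_x$ (spin up) and $b_x$ (spin down), which obey the canonical anticommutation relations. In the Hubbard model, their evolution is generated by
\begin{equation}\label{H}
H=\sum_{x,y}h_{xy}\,(a_x^*a_y+b_x^*b_y)+U\sum_x\Big(a_x^*a_x-\frac12\Big)\Big(b_x^*b_x-\frac12\Big),
\end{equation}
where $U\in\R$, $h_{xy}=-1$ if $x$ and $y$ are neighbors, and $h_{xy}=0$ otherwise. The symbol of $h$ is the dispersion law $\epsilon(k)=-2\sum_i\cos k^i$ (coordinates are written as superscripts).
\medskip

In every dimension, $H$ commutes with the particle numbers $N_\uparrow=\sum_xa_x^*a_x$ and $N_\downarrow=\sum_xb_x^*b_x$, with
\[
S^+=\sum_xa_x^*b_x,\qquad \eta^+=\sum_x(-1)^{x^1+\dots+x^d}\,a_x^*b_x^*,
\]
and with the adjoints $S^-$, $\eta^-$. These six quantities generate the $SO(4)$ symmetry of the model (cf.\ \cite{YZ}). We set
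\[
\VV:=\operatorname{span}\{H,N_\uparrow,N_\downarrow,S^+,S^-,\eta^+,\eta^-\}.
\]
When $d=1$, there are infinitely many other conservation laws \cite{Sha}. When $d\ge2$, one expects that there are none, and the usual thermodynamic and hydrodynamic descriptions of the model take this for granted.
\medskip

For conserved quantities of \emph{finite range}, this expectation was confirmed by Futami \cite{Fut}. He used a method introduced by Shiraishi \cite{Shi} and brought to higher dimensions in \cite{ST,Chi}. Finite range is however too restrictive for statistical mechanics. In the Heisenberg chain, charges with exponential tails are needed to predict the state reached at large times \cite{IDW,IMPZ}. In the Hubbard model at large $|U|$, a quasi-local dressing of the number of doubly occupied sites is conserved up to almost exponentially long times \cite{ADHH}, and results on finite range do not prevent it from having an exactly conserved version. The exclusion of quasi-local charges is discussed in \cite{ST}, where partial results are given for spin models. It is stated as an open question in \cite{DHM}, even for generic Hamiltonians. We solve this problem for the Hubbard model.
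\medskip

We call \emph{quasi-local charge} a formal sum $Q=\sum_\Lambda\Phi(\Lambda)$ over the finite subsets of $\Z^d$, where $\Phi(\Lambda)$ is an even polynomial in the fields located in $\Lambda$ and their adjoints, and
\begin{equation}\label{decay}
\sup_x\sum_{\Lambda\ni x}e^{\mu\diam\Lambda}\,\|\Phi(\Lambda)\|<\infty\qquad\text{for some }\mu>0 .
\end{equation}
Two charges are identified when they have the same commutator with every local observable. Note that $[H,Q]:=\sum_\Lambda[H,\Phi(\Lambda)]$ is again a quasi-local charge. Our main result reads as follows.

\begin{theorem}\label{th:main}
Let $d\ge2$, $U\ne0$ and $\Omega\in\R$. Let $Q$ be a quasi-local charge such that
\begin{equation}\label{cons}
[H,Q]=\Omega\,Q .
\end{equation}
If $\Omega=0$, then $Q\in\VV$. If $\Omega\ne0$, then $Q=0$.
\end{theorem}

The next remark delimits the scope of this statement.

\begin{remark}
Both assumptions on the model are necessary. The charges of \cite{Sha} are counterexamples when $d=1$, and every translation invariant hopping term is conserved when $U=0$. The decay \eqref{decay} is measured in operator norm, and we make no claim about the larger class of pseudolocal charges \cite{IMPZ}.

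Since $Q$ need not be translation invariant, the theorem also excludes exponentially localized integrals of motion. Since $\Omega$ is arbitrary, the conserved charges still belong to $\VV$ when a chemical potential or a uniform Zeeman field is added to $H$: it suffices to decompose $Q$ under the gauge group. Finally, a self-adjoint element of $\VV$ can generate a periodic group only if it has no component along $H$, as one sees in the one-particle sector after an $SO(4)$ rotation. Thus there is no hidden $U(1)$ symmetry with a quasi-local generator, and the dressed number of doubly occupied sites of \cite{ADHH} has no exact counterpart in the class \eqref{decay}.
\end{remark}

The proofs in \cite{Shi,ST,Chi,Fut} start from the terms of $Q$ of largest diameter, which do not exist here. Another classical approach is to observe that the one-particle part of $Q$ must be a collision invariant \cite{CM,ZS}, and such invariants are well understood when $d\ge2$ \cite{Spo,BD}. This takes care of the one-particle part, but it says nothing about charges carried by bound states. The difficulty is real: if the number of electrons is fixed and $|U|$ is large enough, the spectrum of $H$ splits into bands, and the band index is exactly conserved.

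We therefore keep finitely many spin down electrons, and place them in a Fermi sea of spin up electrons. We first show that, at bounded energy, these impurities are strictly slower than the fastest free electrons. The latter can then be used as probes. We send probes which are fast in the direction $x^2$, and we let their momentum in the direction $x^1$ tend to $\pi/2+i\infty$. This is where two dimensions are needed. Only the Born term survives in the limit, and we learn that the charge commutes with the low frequency part of the impurity density. A second computation, with two probes coming from opposite sides, enlarges the frequency window by a fixed amount. By iteration we reach all frequencies, whatever the size of $U$.

Several tools in this argument are classical. Scattering amplitudes are written with retarded commutators as in \cite{LSZ}, and the extraction of the Born term at large complex momenta goes back to \cite{Fad,SU}. The idea that a gap in the spectrum of a field is very restrictive is familiar in relativistic theory \cite{Gre}. On the lattice there is no exact light cone, and the amplitudes are not known to be analytic. We replace analyticity by a quasi-analytic continuation, which requires a commutator bound with the exact one-particle rate.
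\medskip

We finally give a consequence for stationary states. A charge whose terms $\Phi(\Lambda)$ are self-adjoint generates a strongly continuous group $\tau^Q$ of automorphisms of the field algebra (cf.\ \cite{NSY}). By a Gibbs state of $Q$ we mean a KMS state of $\tau^Q$ at inverse temperature $1$.

\begin{theorem}\label{th:gibbs}
Let $d\ge2$ and $U\neq0$. Assume that a Gibbs state of a self-adjoint quasi-local charge $Q$ is invariant under the Hubbard dynamics $\tau^H$. Then $Q\in\VV$, that is, the state is a grand canonical equilibrium state of the Hubbard model.
\end{theorem}

Section \ref{sec2} contains the proof of Theorem \ref{th:main}. Theorem \ref{th:gibbs} is deduced from it in Section \ref{sec3}.

\section{Proof of the main result}\label{sec2}

From now on $d\ge2$ and $U\ne0$. The letters $C,c$ denote positive constants which may change from line to line, and $\la t\ra=1+|t|$.
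\medskip

We begin with the system of impurities. Let $\FF$ be the fermionic Fock space over $\ell^2(\Z^d)$, with annihilation operators $\fa(f)$, and let $\Pi_\pm=\one(\pm h>0)$. The formula
\[
a_x=\fa(\Pi_+\delta_x)+\fa^*(\Pi_-\delta_x)
\]
defines an irreducible representation of the spin up fields, whose vacuum is the half-filled Fermi sea. The operator $L_0=d\Gamma(|h|)\ge0$ satisfies $[L_0,a_x]=-\sum_yh_{xy}a_y$. We write $a_x^+=a_x^*$, $a_x^-=a_x$, $n_x=a_x^*a_x$ and $a^\pm(f)=\sum_xf(x)a_x^\pm$, so that both $a^+(f)$ and $a^-(f)$ are linear in $f$.

For $m\ge1$, we consider on $\HH=\ell^2((\Z^d)^m)\otimes\FF$ the operator
\[
L=L_0+\sum_{j=1}^m\big(h_j+Un_{X_j}+2d+|U|\big)\ \ge L_0,
\]
where $X_j$ is the position of the $j$-th impurity and $h_j$ is its hopping operator. We set
\[
\alpha_t(K)=e^{itL}Ke^{-itL},\qquad |X|=\max_{i,j}|X_j^i|,\qquad \rho(g)=\sum_jg(X_j).
\]
If $W=\exp(\sum_j\lambda_jX_j^i)$ with real $\lambda_j$, the anti-self-adjoint part of $WLW^{-1}$ has norm at most $2\sum_j\sinh|\lambda_j|$. This gives the Combes--Thomas type bound (cf.\ \cite{CT})
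\begin{equation}\label{CT}
\|We^{itL}W^{-1}\|\le\exp\Big(2|t|\sum_j\sinh|\lambda_j|\Big).
\end{equation}
The same bound holds when some impurities are removed, and for $e^{ith}$. We say that $\varphi\in\HH$ is \emph{localized} if $e^{\mu|X|}\varphi\in\HH$ for some $\mu>0$. Taking $\lambda_j$ of order $1/\la t\ra$ in \eqref{CT}, we get for such vectors and all $N$
\begin{equation}\label{moments}
\|\la X\ra^Ne^{itL}\varphi\|\le C_N\la t\ra^N .
\end{equation}

We say that an operator $A$ on $\HH$ is \emph{attached} (to the impurities) if its kernel $A(\bx,\bx')$, $\bx,\bx'\in(\Z^d)^m$, consists of even operators on $\FF$ such that, for some $\mu>0$,
\begin{equation}\label{att}
\|A(\bx,\bx')\|\le Ce^{-\mu\diam(\bx,\bx')},\qquad
\|[A(\bx,\bx'),a_y^\pm]\|\le Ce^{-\mu\diam(\bx,\bx',y)} .
\end{equation}
Here the diameters are those of the sets of $2m$ and $2m+1$ points of $\Z^d$ involved. By Schur's test, attached operators are bounded, form a $*$-algebra, preserve localized vectors, and satisfy
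\begin{equation}\label{Aa}
\|[A,a^\pm(f)]\|\le C\|f\|_\infty .
\end{equation}
The largest part of this section is devoted to the following intermediate result.

\begin{proposition}\label{prop}
Let $A$ be an attached operator whose kernel is antisymmetric in the $m$ points of $\bx$ and in those of $\bx'$. Assume that $\alpha_t(A)=e^{i\Omega t}A$ for all $t$. If $m=1$ and $\Omega=0$, then $A$ is a multiple of the identity. In all other cases, $A=0$.
\end{proposition}

We prepare its proof with two lemmas of complex analysis. Let
\[
\ell(r)=\log^{3/2}(10+r),\qquad w(r)=r/\ell(r).
\]
The function $w$ is increasing, and $w(sr)\ge s\,w(r)$ for $0\le s\le1$. We denote by $\TT$ the set of $\chi\in C_c^\infty(\R)$ such that $\|\chi^{(n)}\|_\infty\le C_\chi^{n+1}\,n!\,\ell(n)^n$ for all $n$, with some $C_\chi\ge1$. It is invariant under translations and dilations. Since $\sum_n1/(n\ell(n))<\infty$, it contains nonnegative functions of integral $1$ \cite[Theorem 1.3.5]{Hor}.

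\begin{lemma}\label{lem:osc}
For $\chi\in\TT$, there exist $C,c>0$ with the following property. If $r\ge0$, and if $G$ is an entire function such that, for one choice of the sign, $|G(p\pm iy)|\le e^{-ry}$ for $p\in\supp\chi$ and $0\le y\le1$, then $|\int\chi G|\le Ce^{-cw(r)}$.
\end{lemma}

\begin{proof}
Let $n=\lfloor r\rfloor$, $y_0=1/(2C_\chi\ell(n+1))$ and $\tilde\chi(p+iy)=\sum_{l\le n}\chi^{(l)}(p)(iy)^l/l!$. For $|y|\le y_0$ we have $|\tilde\chi|\le C$ and $|\bar\partial\tilde\chi|\le C(n+1)\ell(n+1)2^{-n}$. Stokes' formula for $\tilde\chi G$ between the lines $y=0$ and $y=\pm y_0$ bounds the integral by $Ce^{-ry_0}+Ce^{-cr}$.
\end{proof}

Complex momenta will always be written $k=\pi/2+\theta+i\kappa$, with $\theta,\kappa\in\R$.

\begin{lemma}\label{lem:uc}
Let $(F_T)_{T\ge0}$ be entire functions such that $F_0=0$ and, for $T<T'$, $|\theta|\le1$ and $\kappa\ge0$,
\[
|F_{T'}(k)-F_T(k)|\le C\int_T^{T'}\exp\big(-cw(u)+2u\,\theta^2\sinh\kappa\big)\,du .
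\]
If $F_T\to0$ pointwise on a real neighborhood of $\pi/2$ as $T\to\infty$, then $F_T(\pi/2+i\kappa_0)\to0$ for every $\kappa_0>0$.
\end{lemma}

\begin{proof}
Define $\theta_T>0$ by $4\theta_T^2\sinh(2\kappa_0)=c/\ell(T)$, and take $T$ large. On the rectangle $|\theta|\le\theta_T$, $0\le\kappa\le2\kappa_0$, the integrand is at most $e^{-cw(u)/2}$ for $u\le T$. Hence $|F_T|\le C_1:=C\int_0^\infty e^{-cw/2}$ there. On the lower side the limit vanishes, so that $|F_T|\le C_1e^{-cw(T)/2}$. With $\beta=\pi/(2\theta_T)$, the maximum principle gives on the rectangle
\[
\log\frac{|F_T|}{C_1}\le-\frac c2\,w(T)\cos(\beta\theta)\,\frac{\sinh(\beta(2\kappa_0-\kappa))}{\sinh(2\beta\kappa_0)} .
\]
At $\theta=0$, $\kappa=\kappa_0$, the right-hand side equals $-cw(T)/(4\cosh(\beta\kappa_0))$. It tends to $-\infty$ because $\beta=O(\log^{3/4}T)$.
\end{proof}

A free electron has speed at most $2$ along each axis. We next show that the impurities are slowed down by the sea. Let $\DD(E)$ be the span of the vectors $\chi(L)\varphi$, where $\varphi$ is localized and $\chi\in\TT$ is supported in $(-\infty,E)$. By \eqref{moments}, these vectors have finite moments of all orders in $|X|$. Those for which $\supp\chi$ lies in a given open interval $I\subset(-\infty,E)$ span a dense subspace of $\one_I(L)\HH$.

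\begin{lemma}\label{lem:slow}
For every $E>0$, there exists $v\in(0,2)$ such that each $\psi\in\DD(E)$ satisfies, with constants depending on $\psi$,
\[
\|\one(|X|>v|t|)\,e^{-itL}\psi\|\le Ce^{-cw(|t|)},\qquad t\in\R .
\]
\end{lemma}

\begin{proof}
Let $\mathbf e$ be one of the $2d$ unit vectors of $\Z^d$, and let $D_x$ be the projection $(n_{x+\mathbf e}-n_x)^2$. We first claim that, for all $x$ and all integers $M\ge1$,
\begin{equation}\label{static}
\frac1M\sum_{l=0}^{M-1}D_{x+l\mathbf e}\ge c-\frac CM\,L_0 .
\end{equation}
Indeed $D_x\ge K_x:=a_x^*a_{x+\mathbf e}+a_{x+\mathbf e}^*a_x$, and the vacuum expectation of $K_x$ is $c_0=\la\delta_0,|h|\Pi_-\delta_0\ra/d>0$. After normal ordering, each term of $K_x-c_0$ has an operator $\fa$ on its right or an operator $\fa^*$ on its left. For a unit vector $\psi$, we deduce that
\[
\la\psi,K_x\psi\ra\ge\frac{c_0}2-C\sum_{y\in\{x,x+\mathbf e\}}\sum_\pm\|\fa(\Pi_\pm\delta_y)\psi\|^2 .
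\]
For $s>0$, each square is at most $2\|\one(|h|\le s)\delta_0\|^2+2\|\fa(\one(\pm h>s)\delta_y)\psi\|^2$. The first term tends to $0$ with $s$. The sum of the second one over $y\in\Z^d$ is at most $2s^{-1}\la\psi,L_0\psi\ra$. Fixing $s$ small, we obtain \eqref{static}.
\medskip

Let now $Y=\mathbf e\cdot X_j$, let $\Theta$ be the translation of the $j$-th impurity by $\mathbf e$, and let $\xi=1-i\Theta$. One computes
\[
i[L,Y]=2-\xi^*\xi,\qquad \dot\xi:=i[L,\xi]=U\Theta\,(n_{X_j+\mathbf e}-n_{X_j}),
\]
and $[L,\dot\xi]$ is bounded. Thus $\alpha_s(\xi)=\xi+s\dot\xi+O(s^2)$. For $\tau=1/M$ and $\|\psi\|=1$, it follows that
\[
\int_0^\tau\|\alpha_s(\xi)\psi\|^2ds\ge c\tau^3\big(M^2\|\xi\psi\|^2+\|D_{X_j}\psi\|^2\big)-C\tau^5 .
\]
Moreover $\|D_{X_j+l\mathbf e}\psi\|=\|D_{X_j}(i\Theta)^l\psi\|\le\|D_{X_j}\psi\|+l\|\xi\psi\|$. By \eqref{static}, the parenthesis is therefore at least $c-C\tau\la\psi,L\psi\ra$. For $\tau$ small, we get
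\begin{equation}\label{step}
\alpha_\tau(Y)-Y\le\tau(v_0+\varepsilon L),\qquad v_0=2-c\tau^2,\quad\varepsilon=C\tau^3 .
\end{equation}
We fix $\tau$ so small that $v_0+\varepsilon E<2$, and we choose $v\in(v_0+\varepsilon E,2)$. Applying $\alpha_{-\tau}$ to the inequality for $-\mathbf e$, we see that $\alpha_{-\tau}(Y)-Y$ obeys the same bound. It is thus enough to treat large positive $t$.
\medskip

For small $\gamma>0$, the operator $e^{\gamma Y}Le^{-\gamma Y}-L$ is bounded, analytic in $\gamma$ and $O(\gamma)$. Since $L\ge0$, we have in norm
\[
e^{\gamma Y}e^{-i\tau L-\gamma\varepsilon\tau L}e^{-\gamma Y}
=e^{-i\tau L}\big(1+\gamma(\alpha_\tau(Y)-Y)\big)e^{-\gamma\varepsilon\tau L}+O(\gamma^2).
\]
By \eqref{step}, the square of the middle factor is at most $\exp(2\gamma\tau(v_0+\varepsilon L)+C\gamma^2)$. The whole expression hence has norm at most $e^{\gamma\tau v_0+C\gamma^2}$, and by iteration
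\begin{equation}\label{tilt}
\|e^{\gamma Y}e^{-itL-\gamma\varepsilon tL}e^{-\gamma Y}\|\le Ce^{\gamma t(v_0+C\gamma)} .
\end{equation}
Let finally $\psi=\chi(L)\varphi$. We write $e^{\gamma\varepsilon t\lambda}\chi(\lambda)=\int\zeta(s)e^{is\lambda}ds$, where $|\zeta(s)|\le Ce^{\gamma\varepsilon tE-cw(|s|)}$ by Lemma \ref{lem:osc}. Then
\[
e^{-itL}\psi=\int\zeta(s)\,e^{-itL-\gamma\varepsilon tL}\,e^{isL}\varphi\,ds .
\]
We use \eqref{CT} and \eqref{tilt} for $|s|\le\varepsilon't$, and the decay of $\zeta$ for $|s|>\varepsilon't$. This yields
\[
\|\one(Y>vt)e^{-itL}\psi\|\le Ce^{-\gamma t(v-v_0-\varepsilon E-3\varepsilon'-C\gamma)}+Ce^{\gamma\varepsilon tE-cw(\varepsilon't)} .
\]
We conclude by fixing $\varepsilon'$ small, and then taking $\gamma=c'/\ell(t)$ with $c'$ small.
\end{proof}

We now introduce the probes. If $f^\pm_t=e^{\mp ith}f^\pm_0$ with $f_0^\pm\in\ell^2$, the field $a^\pm(t):=\alpha_t(a^\pm(f_t^\pm))$ satisfies
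\begin{equation}\label{field}
\frac{d}{dt}a^\pm(t)=B^\pm(t):=\pm iU\sum_j\alpha_t\big(f_t^\pm(X_j)\,a^\pm_{X_j}\big).
\end{equation}
We shall need $B^\pm$ for exponentially growing waves. Given $\kappa\in\R$, we call \emph{vertex of sign $\pm$} an operator $V_\pm=g(X_j)a^\#_{X_j}$, where $\#\in\{+,-\}$ and $|g(x)|\le e^{\pm\kappa x^1}$. Vertices and $e^{itL}$ act continuously on the space $\EE$ of vectors $\varphi$ such that $e^{r|X|}\varphi\in\HH$ for all $r$. Products are computed on $\EE$, and norms are those of their extensions to $\HH$. We call \emph{transverse} an operator $O=\sum_jo_j$, where $o$ is a bounded finite range operator on $\ell^2(\Z^d)$ which commutes with $x^1$.

The following bound is of Lieb--Robinson type \cite{LR}. Its point is that the rate $\lambda$ does not depend on $U$. As in the self-avoiding expansions of \cite{CL}, each impurity is added to the support only once.

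\begin{lemma}\label{lem:LR}
Let $O$ be transverse. There exist $C,N$, independent of $\kappa$, such that with $\lambda=2\sinh|\kappa|$, all vertices satisfy
\begin{align*}
\|\{\alpha_s(V_+),\alpha_t(V_-)\}\|&\le C\la s-t\ra^Ne^{\lambda|s-t|}&&\text{for }s,t\in\R,\\
\|\{[O,\alpha_s(V_\pm)],\alpha_t(V_\mp)\}\|&\le C\la t\ra^Ne^{\lambda(|s|+|t|)}&&\text{for }t\le s\le0 .
\end{align*}
\end{lemma}

\begin{proof}
We write $[\cdot,\cdot\}$ for the graded commutator. For a nonempty set $J$ of impurities, let $\mathcal M_J$ be the set of even or odd operators on $\EE$ which act trivially on the impurities outside $J$. A \emph{test of sign $\pm$} on $\mathcal M_J$ is either a multiplication,
\[
K\mapsto e^{\pm\kappa X_j^1}K\quad\text{or}\quad K\mapsto Ke^{\pm\kappa X_j^1},\qquad j\in J,
\]
or a bracket $K\mapsto[a^\#(f),K\}$, where $f$ decays faster than any exponential and $\|e^{\mp\kappa x^1}f\|_2\le1$. Tests commute with each other up to a sign. Taking suprema over the tests $\pi_\pm$ of sign $\pm$, we define
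\[
\NN_1^J(K)=\sup\|\pi_-K\|,\qquad \NN_2^J(K)=\sup\|\pi_-\pi_+K\|\ \ge\|K\| .
\]

\emph{Step 1.} We claim that for $K\in\mathcal M_J$, vertices carried by the impurity $j$, and $J'=J\cup\{j\}$,
\begin{equation}\label{s1}
\|[V_-,K\}\|\le C\NN_1^J(K),\qquad\NN_1^{J'}([V_+,K\})\le C\NN_2^J(K),
\end{equation}
and that, if $j\notin J$,
\begin{equation}\label{s1b}
\NN_r^{J'}([n_{X_j},K])\le C\NN_r^J(K),\qquad r=1,2 .
\end{equation}
Assume first that $j\in J$. A vertex is the product of $e^{\pm\kappa X^1_j}$ and of a contraction which commutes with all positions. Moreover, a bracket of sign $-$ applied to $V_+$ gives a function of $X_j$ bounded by $1$. Then \eqref{s1} follows from the Leibniz rule. Note that, in this case, only pairs of tests in which $\pi_+$ is a multiplication are used.

Assume now that $j\notin J$. All the operators are diagonal in $X_j$, and we fix $X_j=y$. By the Leibniz rule, a test of sign $\pm$ either acts on $K$, or produces a scalar of modulus at most $e^{\pm\kappa y^1}$. The coefficient $g(y)$ of a vertex is also such a scalar. Each resulting term is a product of scalars times $[M_y,K'\}$, where $M_y\in\{1,a_y^\pm,n_y\}$ and $K'$ is the image of $K$ under the remaining tests. If there is no scalar, or if there are two (of opposite signs), the term is bounded by $2\|K'\|$. If there is exactly one, the term is bounded by $2\max_\#\|[a^\#(e^{\pm\kappa y^1}\delta_y),K'\}\|$, so that the scalar is converted into a test of the same sign. This proves the claim.
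\medskip

\emph{Step 2.} Let $\alpha^J$ be the dynamics in which only the impurities of $J$ are present. We claim that
\begin{equation}\label{s2}
\NN_r^J(\alpha_t^JK)\le C\la t\ra^3e^{r\lambda|t|}\,\NN_r^J(K),\qquad r=1,2 .
\end{equation}
We take $t\ge0$, the other case being identical. By \eqref{CT}, moving a multiplication through $\alpha^J_t$ costs a factor $e^{\lambda t}$. This settles the case in which all the tests are multiplications. For a bracket, \eqref{field} gives
\begin{equation}\label{bracket}
[a^\pm(f_0),\alpha^J_tK\}=\alpha^J_t[a^\pm(f_t),K\}\mp iU\sum_{j\in J}\int_0^t\alpha_s^J\big[f_s(X_j)a^\pm_{X_j},\alpha^J_{t-s}K\big\}\,ds .
\end{equation}
Here $e^{-\lambda s}f_s$ defines a bracket and a vertex of the same sign as $f_0$. Taking norms in \eqref{bracket} and using the case of multiplications, we obtain \eqref{s2} for $r=1$, with $\la t\ra$ in place of $\la t\ra^3$. Applying to \eqref{bracket} a multiplication of the opposite sign, we treat in the same way the pairs made of one bracket and one multiplication, again with a factor $\la t\ra$. For two brackets, we apply $\NN_1^J$ to \eqref{bracket}, written for the bracket of sign $+$. We then use the case $r=1$, Step 1 with $j\in J$, and the pairs already treated.
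\medskip

\emph{Step 3.} For $K\in\mathcal M_J$, Duhamel's formula reads
\[
\alpha_t(K)=\alpha_t^J(K)+iU\sum_{j\notin J}\int_0^t\alpha_{t-s}\big([n_{X_j},\alpha_s^JK]\big)\,ds,
\]
and the commutator belongs to $\mathcal M_{J\cup\{j\}}$. The iteration of this formula stops after fewer than $m$ steps. By \eqref{s1b} and \eqref{s2}, we can therefore write
\[
\alpha_t(K)=\sum_{J'\supset J}K_{J'},\qquad K_{J'}\in\mathcal M_{J'},\qquad\NN_r^{J'}(K_{J'})\le C\la t\ra^{4m}e^{r\lambda|t|}\NN_r^J(K).
\]
Since $\NN_1^{\{j\}}(V_+)\le1$, this and \eqref{s1} give the first bound of the lemma. For the second one, we have to estimate $\{\alpha_{s-t}([\alpha_{-s}(o_j),V_+]),V_-\}$. As $o$ commutes with $x^1$, we have $\NN_2^{\{j\}}(o_j)\le\|o\|$. We use the above decomposition with $r=2$ during the time $|s|$, then \eqref{s1}, then the decomposition with $r=1$ during the time $|t|-|s|$, and \eqref{s1} again. The total exponent is $\lambda(|s|+|t|)$. The signs are exchanged by changing $\kappa$ into $-\kappa$.
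\end{proof}

In the next three lemmas, $A$ is an attached operator which commutes with $e^{itL}$. We fix $E_*>0$, take the corresponding $v$ from Lemma \ref{lem:slow}, and set
\[
\omega(p)=-2\cos p,\qquad\delta=\sqrt{4-v^2},\qquad\PP=\{p\in(0,\pi):\ 2\sin p>v\},
\]
so that $\omega(\PP)=(-\delta,\delta)$. Both $A$ and $A^*$ preserve $\DD(E_*)$. For given $\psi,\psi'\in\DD(E_*)$, we abbreviate
\[
\br{K}:=\la\psi',[A,K]\psi\ra=\la A^*\psi',K\psi\ra-\la\psi',KA\psi\ra .
\]

Let $f^\pm_t$ be as in \eqref{field}, let $\varrho(t)=\alpha_t(\rho(f_t^+f_t^-))$, and let $O$ be transverse. We define
\begin{align}
M_T&=iU\int_{-T}^T\varrho(t)\,dt+\iint_{-T<t<s<T}\{B^-(s),B^+(t)\}\,ds\,dt,\label{M}\\
R_T&=iU\int_{-T}^0[O,\varrho(t)]\,dt\notag\\
&\qquad+\iint_{-T<t<s<0}\Big(\{[O,B^-(s)],B^+(t)\}-\{[O,B^+(s)],B^-(t)\}\Big)ds\,dt.\label{R}
\end{align}
For square summable waves, we have
\begin{equation}\label{MR}
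M_T=\{a^-(-T)-a^-(T),\,a^+(-T)\},\qquad R_T=-\{[O,a^+(-T)],\,a^-(-T)\}.
\end{equation}
The first identity follows from \eqref{field} and $\{a^\mp(t),B^\pm(t)\}=\pm iU\varrho(t)$. For the second one, the Jacobi identity gives
\[
\frac d{dt}\{[O,a^+],a^-\}=iU[O,\varrho]+\{[O,a^+],B^-\}-\{[O,a^-],B^+\},
\]
and $[O,a^\pm(t)]=-\int_t^0[O,B^\pm(s)]\,ds$ because $O$ commutes with $a^\pm(0)$.
\medskip

We now choose the waves. For $\chi_\pm\in\TT$ supported in $\PP$ and $n\in\Z$, let
\[
\phi_t^+(n)=\int\chi_+(p)e^{ipn-i\omega(p)t}dp,\qquad\phi_t^-(n)=(-1)^n\int\chi_-(p)e^{-ipn-i\omega(p)t}dp .
\]
Van der Corput's lemma shows that $\|\phi_t^\pm\|_\infty\to0$ as $|t|\to\infty$. Since $\operatorname{Im}\omega(p+iy)=2\sin p\sinh y$, Lemma \ref{lem:osc} gives
\begin{equation}\label{fast}
|\phi_t^\pm(n)|\le Ce^{-cw(|t|)}\quad\text{if }\pm n/t\le v,\qquad\text{hence}\qquad\|\phi_t^+\phi_t^-\|_\infty\le Ce^{-cw(|t|)} .
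\end{equation}
We regard $\phi_t^\pm$ as functions of $x^2$, and we set, for $k\in\mathbb C$ and $\varsigma=\pm1$,
\begin{equation}\label{waves}
f_t^+(x)=e^{ikx^1-i\omega(k)t}\,\phi_t^+(x^2)\,i^{x^3+\dots+x^d},\qquad
f_t^-(x)=\varsigma^{x^1}e^{-ikx^1+i\varsigma\omega(k)t}\,\phi_t^-(x^2)\,i^{-x^3-\dots-x^d}.
\end{equation}
These functions solve $i\partial_tf^\pm=\pm hf^\pm$. \emph{We always take $\varsigma=1$ in $M_T$ and $\varsigma=-1$ in $R_T$.} The resulting expressions \eqref{M} and \eqref{R} are denoted by $M_T(k)$ and $R_T(k)$.

For real $k$, we also use \emph{$\varepsilon$-smeared waves}. They are obtained by averaging the plane wave solutions which appear in \eqref{waves} in the directions other than $x^2$, against smooth probability densities supported within distance $\varepsilon$ of their momenta. They are square summable solutions, bounded by $|\phi_t^\pm(x^2)|$, and they converge pointwise to \eqref{waves} as $\varepsilon\to0$. By \eqref{Aa}, they satisfy
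\begin{equation}\label{asym}
\|[A,a^\pm(t)]\|\to0\qquad\text{as }|t|\to\infty .
\end{equation}

\begin{lemma}\label{lem:born}
Let $\psi,\psi'\in\DD(E_*)$.

{\rm(i)} We have $\displaystyle\int_\R\br{\alpha_t(\rho(\phi_t^+\phi_t^-))}\,dt=0$.

{\rm(ii)} Assume that $\br{R_T}\to0$ as $T\to\infty$ for the $\varepsilon$-smeared waves, whenever $|k-\pi/2|$ and $\varepsilon$ are small enough. Then $\br{[O,\rho((-1)^{x^1}\phi_0^+\phi_0^-)]}=0$.
\end{lemma}

\begin{proof}
We treat both cases together. Let $F_T(k)$ be $\br{M_T(k)}$ in case (i) and $\br{R_T(k)}$ in case (ii). Let $K(s,t)$ be the integrand of the corresponding double integral, and $u=\max(|s|,|t|)$. We put $\Delta=s-t$ in case (i) and $\Delta=|s|+|t|$ in case (ii), so that $\Delta\le2u$.
\medskip

\emph{Step 1.} The factors of \eqref{waves} containing $\omega(k)$ contribute to $K$ a scalar of modulus $e^{-2\Delta\cos\theta\sinh\kappa}$. For $\kappa\ge0$, Lemma \ref{lem:LR} thus gives
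\begin{equation}\label{Knorm}
\|K(s,t)\|\le C\la u\ra^Ne^{2u\theta^2\sinh\kappa},
\end{equation}
with $C$ independent of $k$. The matrix elements of $K$ between vectors of $\EE$ are entire in $k$. Since $\|K\|$ is locally bounded by Lemma \ref{lem:LR}, all its matrix elements are entire.

To improve \eqref{Knorm}, consider the factor $B^\pm(t_0)$ of $K$ with $|t_0|=u$ (in case (ii), $t_0=t$). We split its $j$-th term according to whether $|X_j^2|\le vu$ or not. The first part gains a factor $Ce^{-cw(u)}$ in \eqref{Knorm}, by \eqref{fast}. The contribution $K'$ of the second part still obeys \eqref{Knorm}. It is an anticommutator with an operator which is annihilated on both sides by $1-\Pi$, where $\Pi=\alpha_{t_0}(\one(|X^2_j|>vu))$. Hence $(1-\Pi)K'(1-\Pi)=0$, and
\[
|\la\varphi',K'\varphi\ra|\le\|K'\|\big(\|\Pi\varphi'\|\|\varphi\|+\|\varphi'\|\|\Pi\varphi\|\big).
\]
Lemma \ref{lem:slow} applies to $\psi$, $\psi'$, $A\psi$ and $A^*\psi'$. Absorbing the power of $\la u\ra$, we end up with
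\begin{equation}\label{Kform}
|\br{K(s,t)}|\le C\exp\big(-cw(u)+2u\theta^2\sinh\kappa\big).
\end{equation}
By \eqref{fast}, the integrands of the single integrals are $O(e^{-cw(|t|)})$ for $|\theta|\le1$ and $\kappa\ge0$. Thus $F_T$ satisfies the bound required in Lemma \ref{lem:uc}.
\medskip

\emph{Step 2.} Let $k$ be real and close to $\pi/2$. For smeared waves, $\br{M_T}\to0$ by \eqref{MR} and \eqref{asym}, and $\br{R_T}\to0$ by assumption. The bounds of Step 1 hold for these waves with $\kappa=0$, uniformly in $\varepsilon$, and the integrands converge strongly as $\varepsilon\to0$. By dominated convergence, $F_\infty(k):=\lim_TF_T(k)=0$. Lemma \ref{lem:uc} then yields
\begin{equation}\label{line}
F_\infty(\pi/2+i\kappa)=0\qquad\text{for all }\kappa>0 .
\end{equation}

\emph{Step 3.} We take $\theta=0$ and let $\kappa\to\infty$. We claim that, with $P_r=\one(|X|\le r)$,
\begin{equation}\label{crude}
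\|P_rK(s,t)P_r\|\le C\exp\big(2\kappa r+16u\sinh(\kappa/2)-2\Delta\sinh\kappa\big).
\end{equation}
Indeed, let us expand all the brackets. Each product contains two vertices of opposite signs and four propagators, of total duration at most $4u$. We conjugate each propagator by a weight $\exp(\sum\lambda_jX_j^1)$, where $\lambda_j=\pm\kappa/2$ for the one or two impurities which carry a vertex, and $\lambda_j=0$ for the others. The signs are chosen so that $\lambda_j$ flips at each vertex carried by $j$ and cancels its exponential. This is possible even when one impurity carries both vertices, since their signs are opposite. The weights commute with $O$, and each of the two outer weights costs at most $e^{\kappa r}$. So \eqref{crude} follows from \eqref{CT}.

In case (i), \eqref{Knorm} and \eqref{crude} show that $K(s,t)\to0$ weakly for $t<s$. By \eqref{Kform} and dominated convergence, the double integral in \eqref{line} tends to $0$. The single integral does not depend on $k$, so it vanishes.

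In case (ii), $u=|t|\le\Delta$, and we take $r=ue^{3\kappa/4}$. For $\kappa$ large, the right-hand side of \eqref{crude} is at most $Ce^{-u\sinh\kappa}$. The parts of the vectors lying outside the range of $P_r$ are controlled by their moments and by \eqref{Knorm}. Thus
\[
|\br{K(s,t)}|\le Ce^{-u\sinh\kappa}+C\la ue^{3\kappa/4}\ra^{-3},
\]
and the double integral is $O(e^{-3\kappa/2})$. The single integral equals
\[
iU\int_{-\infty}^0e^{4t\sinh\kappa}\,\br{[O,\alpha_t(\rho((-1)^{x^1}\phi_t^+\phi_t^-))]}\,dt .
\]
We multiply \eqref{line} by $4\sinh\kappa$, and obtain (ii) in the limit.
\end{proof}

For a bounded operator $Z$, let $\Sigma(Z)\subset\R^2$ be the complement of the union of all open rectangles $I'\times I$ such that $\one_{I'}(L)Z\one_I(L)=0$. By subdivision, $\one_{I'}(L)Z\one_I(L)=0$ for any compact rectangle disjoint from $\Sigma(Z)$. The first part of Lemma \ref{lem:born} produces a gap in such a set.

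\begin{lemma}\label{lem:gap}
For $q$ in a neighborhood of $\pi$ (depending on $E_*$), the set $\Sigma([A,\rho(e^{iqx^2})])$ contains no point $(E',E)$ with $E,E'<E_*$ and $|E'-E|<\delta$.
\end{lemma}

\begin{proof}
The function $G(q,t)=\br{\alpha_t(\rho(e^{iqx^2}))}$ is bounded and continuous. Let $\hat G(q,\nu)$ be its Fourier transform in $t$, in the sense of distributions. The map
\[
(p_+,p_-)\mapsto(q,\nu)=\big(\pi+p_+-p_-,\ \omega(p_+)+\omega(p_-)\big)
\]
is a diffeomorphism from $\PP^2$ onto an open set containing $\{\pi\}\times[-\delta,\delta]$. Lemma \ref{lem:born}(i) says that the pull-back of $\hat G$ vanishes on all the products $\chi_+\otimes\chi_-$. Since $\TT$ contains mollifiers, this pull-back is zero. Hence $\hat G(q,\cdot)$ vanishes on $(-\delta,\delta)$, for all $q$ in a neighborhood of $\pi$ which does not depend on $\psi,\psi'$.

Let now $\psi,\psi'$ have spectral supports in compact intervals $I,I'$ with $I'-I\subset(-\delta,\delta)$. Then $\hat G(q,\cdot)$ is supported in $I'-I$, so that $G(q,0)=0$. We conclude by density.
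\end{proof}

The second part of Lemma \ref{lem:born} allows us to move the gap. We set $\sigma=(-1)^{x^1+x^2}$.

\begin{lemma}\label{lem:wide}
Let $O$ be transverse, $E,E'<E_*$ and $|\nu|<\delta$. Assume that none of the points
\[
(E',E+2\nu),\qquad(E'-\nu,E+\nu),\qquad(E'-2\nu,E)
\]
belongs to $\Sigma([A,O])$. Then $(E',E)\notin\Sigma([A,[O,\rho(\sigma)]])$.
\end{lemma}

\begin{proof}
Let $Z=[A,O]$. We choose $\varepsilon_0>0$ such that $E+\varepsilon_0<E_*$, $E'+\varepsilon_0<E_*$, and the closed squares of half-side $6\varepsilon_0$ centered at the three points do not meet $\Sigma(Z)$. We take $\psi,\psi'\in\DD(E_*)$ with spectral supports within $\varepsilon_0$ of $E$ and $E'$. Let $\chi_\pm$ be supported close to the point $p\in\PP$ such that $\omega(p)=\nu$. If $|k-\pi/2|$ and $\varepsilon$ are small, both smeared waves are superpositions of time dependences $e^{-i\nu't}$ with $|\nu'-\nu|<\varepsilon_0$.

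Applying \eqref{field} to a time translate of $f^\pm$, we get
\[
\|\alpha_s(a^\pm(t))-\alpha_t(a^\pm(f^\pm_{t-s}))\|\le m|U|\,\Big|\int_0^s\|f^\pm_{t-u}\|_\infty\,du\Big| ,
\]
which is $O(|s|)$ and tends to $0$ as $t\to-\infty$. Let $\zeta$ be a Schwartz function such that $\int\zeta(s)e^{i\nu's}ds$ equals $1$ for $|\nu'-\nu|\le\varepsilon_0$ and $0$ for $|\nu'-\nu|\ge2\varepsilon_0$. Then $\int\zeta(s)f^\pm_{t-s}\,ds=f^\pm_t$. Hence $a^\pm(-T)$ differs by $o(1)$ in norm from $\int\zeta(s)\alpha_s(a^\pm(-T))\,ds$, an operator which shifts spectral supports by $\nu$ up to an error $2\varepsilon_0$.

By \eqref{MR} and \eqref{asym}, we have, with all the fields taken at time $-T$,
\[
[A,R_T]=-Za^+a^-+a^+Za^--a^-Za^++a^-a^+Z+o(1).
\]
Between $\psi'$ and $\psi$, and up to $o(1)$, each of these terms involves $Z$ only in one of the three squares. Thus $\br{R_T}\to0$, and Lemma \ref{lem:born}(ii) applies. When $\chi_\pm$ tend to the Dirac mass at $p$, $\phi_0^+\phi_0^-$ tends boundedly to $(-1)^{x^2}$. We obtain $\br{[O,\rho(\sigma)]}=0$, and conclude by density.
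\end{proof}

\noindent\textit{End of the proof of Proposition \ref{prop}.}
We first assume that $\Omega=0$. Let $M>0$ and $E_*=2M+5$, and let $q$ be as in Lemma \ref{lem:gap}. We set
\[
Z_q=[A,\rho(e^{iqx^2})],\qquad O_0=[L,\rho(e^{iqx^2})],\qquad O_{n+1}=[O_n,\rho(\sigma)].
\]
Then $O_0=\sum_jo_j$, where $o=[h,e^{iqx^2}]$ only contains hopping in the direction $x^2$. This operator commutes with $x^1$ and anticommutes with $\sigma$. Consequently $O_n=2^n\sum_j(o\sigma^n)_j$ is transverse, and $O_n=2^nO_0$ for even $n$.

We claim that $\Sigma([A,O_n])$ does not meet
\[
W_n=\{(E',E):\ E,E'<E_*-n\delta,\ \ |E'-E|<(n+1)\delta\}.
\]
For $n=0$, this follows from Lemma \ref{lem:gap} and $[A,O_0]=[L,Z_q]$. If $(E',E)\in W_{n+1}$, we can find $|\nu|\le\delta/2$ such that $|E'-E-2\nu|<(n+1)\delta$. The three points of Lemma \ref{lem:wide} then lie in $W_n$, which proves the claim by induction.

Since $\delta<2$, there is an even $n$ with $M\le n\delta\le M+4$, and then $[0,M]^2\subset W_n$. Therefore $\one(L\le M)Z_q\one(L\le M)$ commutes with $L$. It is thus the sum of its diagonal blocks over any finite partition of $[0,M]$ into intervals. For a fine partition these blocks vanish by Lemma \ref{lem:gap}. We have shown that, for every $M$,
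\begin{equation}\label{block}
\one(L\le M)\,Z_q\,\one(L\le M)=0\qquad\text{for $q$ in a neighborhood of }\pi .
\end{equation}

Let $\varphi,\varphi'$ be supported in a bounded range of $|X|$, and let $\chi\in\TT$ with $\chi(0)=1$. By \eqref{moments}, $\chi(L/n)\varphi\to\varphi$ for all the norms $\|\la X\ra^N\cdot\|$, and likewise for $\varphi'$. Hence the functions $q\mapsto\la\chi(L/n)\varphi',Z_q\chi(L/n)\varphi\ra$ converge to $\la\varphi',Z_q\varphi\ra$ with all their derivatives. By \eqref{block}, the limit vanishes to infinite order at $\pi$. Being a trigonometric polynomial, it is zero. So $Z_q=0$ for all $q$. Since the axes play symmetric roles, $A$ commutes with $\rho(g)$ for every bounded function $g$ of a single coordinate $x^i$.

It follows that $A$ also commutes with $\exp(\frac\pi2[L,\rho(g)])$, where $g=\one(x^i\le n)$. Up to signs, this unitary operator exchanges the hyperplanes $x^i=n$ and $x^i=n+1$, for all the impurities at once. Therefore $\|A(\bx,\bx')\|$ does not change when a finite permutation of $\Z$ is applied to the $i$-th coordinates of the $2m$ points. If two of these coordinates differ, we can send them arbitrarily far from each other, and \eqref{att} gives $A(\bx,\bx')=0$. Thus the kernel vanishes unless the $2m$ points coincide.

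If $m\ge2$, antisymmetry gives $A=0$. If $m=1$, the same exchanges show that $A(x,x)$ does not depend on $x$. Letting $x\to\infty$ in \eqref{att}, we see that it commutes with all the $a_y^\pm$, so it is a scalar.

Let finally $\Omega\ne0$. The previous case applies to $A^*A$ and $AA^*$. If $A\neq0$, then $m=1$ and $A$ is a multiple of a unitary operator which conjugates $L$ to $L+\Omega$. This is impossible since $L$ is bounded below. \hfill$\square$
\bigskip

We come back to the Hubbard model. A charge is called \emph{neutral} if its terms commute with $N_\uparrow$ and $N_\downarrow$. For such a charge, we may replace $H$ in \eqref{cons} by $H'=H+\frac U2(N_\uparrow+N_\downarrow)\in\VV$, whose interaction is $U\sum_xa_x^*a_xb_x^*b_x$.

We normal order each $\Phi(\Lambda)$ with respect to the empty lattice, and drop the constants. Let $q_{n,m}$ be the resulting antisymmetric kernel of the part of $Q$ which has degree $(n,n)$ in $(a^*,a)$ and degree $(m,m)$ in $(b^*,b)$. The coefficients of $\Phi(\Lambda)$ are vacuum expectations of iterated graded commutators with the fields, so they are bounded by $C_{n,m}\|\Phi(\Lambda)\|$. Hence $q_{n,m}$ decays exponentially in the diameter of its arguments. In particular, $Q$ acts as a bounded operator on each sector with finitely many electrons. The Fock representation is faithful and its vacuum is cyclic. Thus $Q$ is zero as a charge if and only if these operators vanish, that is, if and only if all the $q_{n,m}$ vanish. Applying this to $[H',Q]-\Omega Q$, we see that \eqref{cons} holds in each sector.

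Two more lemmas are needed, in order to identify the kernels $q_{n,0}$.

\begin{lemma}\label{lem:free}
Let $Q$ be a neutral solution of \eqref{cons}. Then $q_{n,0}=0$ unless $n=1$ and $\Omega=0$, in which case $q_{1,0}$ is a convolution kernel. The same holds for $q_{0,n}$.
\end{lemma}

\begin{proof}
Without spin down electrons, $H'$ is quadratic, so that each $q_{n,0}$ satisfies \eqref{cons} separately. We take the Fourier transform in the $2n$ variables, and use $P=k_1+\dots+k_{2n}$ and $\mathbf k=(k_2,\dots,k_{2n})$ as coordinates. This gives
\[
\Big(\epsilon(P-k_2-\dots-k_{2n})+\sum_{l=2}^n\epsilon(k_l)-\sum_{l=n+1}^{2n}\epsilon(k_l)-\Omega\Big)\,\hat q_{n,0}(P,\mathbf k)=0 .
\]
Because of the exponential decay, the distribution $\hat q_{n,0}$ becomes real analytic in $\mathbf k$ once it is tested in $P$. Fix $P_0$. Unless $n=1$, $P_0=0$ and $\Omega=0$, the first factor is nonzero at some point $(P_0,\mathbf k_0)$. Then $\hat q_{n,0}$ vanishes near this point, hence for $P$ near $P_0$ and all $\mathbf k$. In the remaining case, $x\mapsto q_{1,0}(x,x+y)$ is bounded and has a Fourier transform supported at $0$, so it is constant.
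\end{proof}

\begin{lemma}\label{lem:inv}
If moreover $\Omega=0$, the symbol of $q_{1,0}$ is a linear combination of $1$ and $\epsilon$.
\end{lemma}

\begin{proof}
Let $g$ and $\tilde g$ be the (smooth) symbols of $q_{1,0}$ and $q_{0,1}$. We work in the sector with one electron of each spin. Replacing $q_{1,1}$ by a pointwise limit of averages of its translates, we may assume that it is translation invariant. At total momentum $P\ne(\pi,\dots,\pi)$, we get two commuting operators on $L^2(\mathbb T^d)$ (with the normalized measure),
\[
H_P=e_P+U\la1,\cdot\ra1,\qquad Q_P=G_P+\text{a compact operator},
\]
where $e_P(k)=\epsilon(k)+\epsilon(P-k)$ and $G_P(k)=g(k)+\tilde g(P-k)$.

We use the scattering theory of rank one perturbations \cite[Chapter 6]{Yaf}. The multiplication by $e_P$ is absolutely continuous, and the wave operators $W_\pm$ of the pair $(H_P,e_P)$ exist and are complete. Let $\mathcal K$ be the cyclic subspace of $1$, which consists of the functions of $e_P$. The scattering operator $\mathsf S=W_+^*W_-$ is the identity on $\mathcal K^\perp$. On $\mathcal K$, it is the multiplication by
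\[
D(e_P-i0)/D(e_P+i0),\qquad\text{where }D(z)=1+U\la1,(e_P-z)^{-1}1\ra .
\]
This ratio differs from $1$ almost everywhere, because $\operatorname{Im}D(\cdot+i0)$ is $\pi U$ times the spectral density of $1$. So the range of $\mathsf S-1$ is dense in $\mathcal K$.

By compactness, $Q_PW_\pm=W_\pm G_P$, and the same holds with $Q_P^*$ and $\bar G_P$. Hence $G_P$ commutes with $\mathsf S$ and preserves $\mathcal K$. In particular $G_P=G_P1$ is a function of $e_P$, and their gradients are collinear. By continuity, we obtain for all $k,p$ and $i\ne j$
\[
(\partial_ig(k)-\partial_i\tilde g(p))(\sin k^j-\sin p^j)=(\partial_jg(k)-\partial_j\tilde g(p))(\sin k^i-\sin p^i).
\]
This is the usual identity for collision invariants \cite{Spo,BD}. We solve it by taking moments in $p$, as in \cite{BD}. Integration against $\sin p^j$ shows that $\partial_ig$ is a linear combination of $1$, $\sin k^i$ and $\sin k^j$. Its mean in $k^i$ is zero, so $\partial_ig=\beta_i\sin k^i$. Integration against $1$ then shows that $(\beta_i-\beta_j)\sin k^i\sin k^j$ is constant, that is, $\beta_i=\beta_j$.
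\end{proof}

\noindent\textit{End of the proof of Theorem \ref{th:main}.}
We set $\VV_0=\VV$, and $\VV_\Omega=\{0\}$ for $\Omega\neq0$. Let first $Q$ be neutral. By Lemmas \ref{lem:free} and \ref{lem:inv}, after subtracting an element of $\VV_\Omega$, we have $q_{n,0}=0$ for all $n$.

Let $m\ge1$, and assume that $q_{n,l}=0$ for all $n$ and all $l<m$. We write the part of $Q$ of degree $(m,m)$ in $(b^*,b)$ as
\[
\frac1{m!}\sum_{\bx,\bx'}A(\bx,\bx')\,b^*_{x_1}\cdots b^*_{x_m}b_{x_m'}\cdots b_{x_1'},
\]
with an antisymmetric kernel. Here $A(\bx,\bx')$ is a sum, over the sets $\Lambda$ containing the $2m$ points, of even polynomials in the spin up fields of $\Lambda$, of norm at most $C_m\|\Phi(\Lambda)\|$. It is therefore an element of the spin up field algebra, and \eqref{decay} implies \eqref{att}.

On the states with $m$ spin down electrons, $Q$ acts as the operator with kernel $A$. Denoting by $H_\uparrow$ the spin up hopping term, we can thus rewrite \eqref{cons} as
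\[
[H_\uparrow,A]+\sum_{j=1}^m[h_j+Un_{X_j},A]=\Omega A .
\]
Each kernel element of this identity is a norm convergent relation in the spin up field algebra. It holds in the Fock representation, which is faithful, so it also holds in the representation on $\FF$. There it reads $[L,A]=\Omega A$, so that $\alpha_t(A)=e^{i\Omega t}A$. By Proposition \ref{prop}, $A=0$, after subtracting from $Q$ a multiple of $N_\downarrow$ if $m=1$ and $\Omega=0$. Thus $q_{n,m}=0$ for all $n$. By induction on $m$, every neutral solution of \eqref{cons} belongs to $\VV_\Omega$.
\medskip

Let now $Q$ be any solution. The group $\mathsf G=SU(2)\times SU(2)$ generated by $S^\pm$ and $\eta^\pm$ acts by automorphisms which preserve $H$ and the algebra of each site. It therefore acts on the solutions of \eqref{cons}, and it preserves $\VV_\Omega$. If $\zeta$ is a matrix coefficient of a finite dimensional representation, the solution $Q_\zeta=\int_{\mathsf G}\zeta(\mathsf g)\,\mathsf gQ\,d\mathsf g$ (defined term by term) lies in a finite dimensional invariant space of solutions.

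Consider an irreducible component of this space. The central element $-1$ of each factor $SU(2)$ acts as the fermionic parity, hence trivially on charges. Both spins of the component are thus integers, and it contains a nonzero vector of weight $(0,0)$. Averaging the terms of this vector over the gauge group, we see that it is a neutral charge, so it belongs to $\VV_\Omega$. By irreducibility, the whole component lies in $\VV_\Omega$. Hence $Q_\zeta\in\VV_\Omega$.

By the Peter--Weyl theorem, we can let $\zeta$ run through an approximate identity. The commutators of $Q_\zeta$ with local observables then converge to those of $Q$. Since $\VV_\Omega$ has finite dimension, $Q\in\VV_\Omega$. \hfill$\square$

\section{Proof of Theorem \ref{th:gibbs}}\label{sec3}

Let $\mathfrak s$ be a Gibbs state of $Q$ which is invariant under $\tau^H$. For each $t$, it is also a KMS state of the group $s\mapsto\tau^H_{-t}\tau^Q_s\tau^H_t$. In the GNS representation of $\mathfrak s$, both groups are implemented by the modular group \cite[Theorem 5.3.10]{BR}. This representation is faithful because the field algebra is simple. Hence $\tau^Q$ and $\tau^H$ commute.

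Let $\delta_H$ and $\delta_Q$ be their generators, which extend $i[H,\cdot]$ and $i[Q,\cdot]$. If $K$ is a local observable, then so is $\delta_HK$, and $\delta_H\tau_s^Q(K)=\tau^Q_s(\delta_HK)$. We differentiate at $s=0$. Since $\delta_H$ is closed, we get $\delta_H\delta_QK=\delta_Q\delta_HK$. By the Jacobi identity, the charge $[H,Q]$ commutes with every local observable. So $[H,Q]=0$, and Theorem \ref{th:main} gives $Q\in\VV$. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{ADHH} D. Abanin, W. De Roeck, W. W. Ho and F. Huveneers. A rigorous theory of many-body prethermalization for periodically driven and closed quantum systems. {\em Comm. Math. Phys.} {\bf 354} (2017), 809--827.

\bibitem{BR} O. Bratteli and D. W. Robinson. {\em Operator algebras and quantum statistical mechanics 2}. Second edition, Springer, 1997.

\bibitem{BD} M. Breden and L. Desvillettes. Rigorous study of the equilibria of collision kernels appearing in the theory of weak turbulence. {\em Arch. Ration. Mech. Anal.} {\bf 235} (2020), 1151--1176.

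\bibitem{CL} C.-F. Chen and A. Lucas. Operator growth bounds from graph theory. {\em Comm. Math. Phys.} {\bf 385} (2021), 1273--1323.

\bibitem{Chi} Y. Chiba. Proof of absence of local conserved quantities in two- and higher-dimensional quantum Ising models. {\em Phys. Rev. B} {\bf 111} (2025), 195130.

\bibitem{CM} S. Coleman and J. Mandula. All possible symmetries of the $S$ matrix. {\em Phys. Rev.} {\bf 159} (1967), 1251--1256.

\bibitem{CT} J.-M. Combes and L. Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. {\em Comm. Math. Phys.} {\bf 34} (1973), 251--270.

\bibitem{DHM} W. De Roeck, A. Hannani and R. Mehta. Typicality of non-integrability in spin systems. Preprint, arXiv:2612.44921.

\bibitem{Fad} L. D. Faddeev. Increasing solutions of the Schr\"odinger equation. {\em Soviet Phys. Dokl.} {\bf 10} (1966), 1033--1035.

\bibitem{Fut} M. Futami. Absence of nontrivial local conserved quantities in the Hubbard model on the two or higher dimensional hypercubic lattice. Preprint, arXiv:2507.20106.

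\bibitem{Gre} O. W. Greenberg. Heisenberg fields which vanish on domains of momentum space. {\em J. Math. Phys.} {\bf 3} (1962), 859--866.

\bibitem{Hor} L. H\"ormander. {\em The analysis of linear partial differential operators I}. Second edition, Springer, 1990.

\bibitem{IDW} E. Ilievski, J. De Nardis, B. Wouters, J.-S. Caux, F. H. L. Essler and T. Prosen. Complete generalized Gibbs ensembles in an interacting theory. {\em Phys. Rev. Lett.} {\bf 115} (2015), 157201.

\bibitem{IMPZ} E. Ilievski, M. Medenjak, T. Prosen and L. Zadnik. Quasilocal charges in integrable lattice systems. {\em J. Stat. Mech.} (2016), 064008.

\bibitem{LSZ} H. Lehmann, K. Symanzik and W. Zimmermann. On the formulation of quantized field theories II. {\em Nuovo Cimento} {\bf 6} (1957), 319--333.

\bibitem{LR} E. H. Lieb and D. W. Robinson. The finite group velocity of quantum spin systems. {\em Comm. Math. Phys.} {\bf 28} (1972), 251--257.

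\bibitem{NSY} B. Nachtergaele, R. Sims and A. Young. Lieb--Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems. {\em Contemp. Math.} {\bf 717} (2018), 93--115.

\bibitem{Sha} B. S. Shastry. Infinite conservation laws in the one-dimensional Hubbard model. {\em Phys. Rev. Lett.} {\bf 56} (1986), 1529--1531.

\bibitem{Shi} N. Shiraishi. Proof of the absence of local conserved quantities in the XYZ chain with a magnetic field. {\em EPL} {\bf 128} (2019), 17002.

\bibitem{ST} N. Shiraishi and H. Tasaki. The $S=\frac12$ XY and XYZ models on the two or higher dimensional hypercubic lattice do not possess nontrivial local conserved quantities. {\em Ann. Henri Poincar\'e} (2026), arXiv:2412.18504.

\bibitem{Spo} H. Spohn. Collisional invariants for the phonon Boltzmann equation. {\em J. Stat. Phys.} {\bf 124} (2006), 1131--1135.

\bibitem{SU} J. Sylvester and G. Uhlmann. A global uniqueness theorem for an inverse boundary value problem. {\em Ann. of Math.} {\bf 125} (1987), 153--169.

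\bibitem{Yaf} D. R. Yafaev. {\em Mathematical scattering theory: general theory}. American Mathematical Society, 1992.

\bibitem{YZ} C. N. Yang and S. C. Zhang. $SO_4$ symmetry in a Hubbard model. {\em Mod. Phys. Lett. B} {\bf 4} (1990), 759--766.

\bibitem{ZS} V. E. Zakharov and E. I. Schulman. Degenerative dispersion laws, motion invariants and kinetic equations. {\em Physica D} {\bf 1} (1980), 192--202.

\end{thebibliography}
\end{document}
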